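\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,graphicx,hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\Net}{\mathcal N}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\lev}{level}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}

\title{Reliable and Robust Geometric Spanners of Optimal Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we determine how many edges a geometric spanner needs in order to survive an unbounded number of vertex failures. A $(1+\eps)$-spanner is $\nu$-reliable if, after any set $B$ of vertices fails, all but $\nu|B|$ of the survivors are still joined pairwise by paths of stretch $1+\eps$. For fixed $\eps$ and $d$, we show that any $n$ points in $\mathbb R^d$, or in a metric of doubling dimension $d$, have such a spanner with $O(\nu^{-1}\log\nu^{-1}\cdot n\log n)$ edges. If $B$ is independent of the random choices of the construction, then $O(n/\nu)$ edges give the same guarantee in expectation. Both bounds are optimal in $n$ and $\nu$. The previous constructions lost powers of $\log\log n$ already in the plane, and Buchin, Har-Peled and Ol\'ah asked whether this loss can be avoided. We also show that if $k$ failures may damage $O(f(k))$ points, then the optimal size is $\Theta(n\sum_{k\le n}1/f(k))$, under mild regularity conditions on $f$.
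\end{abstract}

\section{Introduction}
A spanner is a sparse network in which every two sites are joined by a nearly direct route. Sites can fail, and a network is useful only if the remaining routes stay short. The classical remedy is a \emph{$k$-fault-tolerant} spanner, which remains a spanner after the removal of any $k$ vertices~\cite{LNS}. However, $k$ must be fixed in advance, and every vertex needs more than $k$ neighbors. Thus preparing for the loss of a constant fraction of the sites costs quadratically many edges.

\begin{table}[ht]
\centering\renewcommand{\arraystretch}{1.5}
\resizebox{\textwidth}{!}{
\begin{tabular}{c||c|c|c}
\hline
\textbf{Guarantee} & \textbf{Previous size} & \textbf{Size in this paper} & \textbf{Tight by}\\ \hline
$\nu$-reliable & $O(\nu^{-6}n\log n(\log\log n)^6)$ \cite{BHO1,FL} & $O(\nu^{-1}\log\nu^{-1}\cdot n\log n)$ & Theorem~\ref{thm:lb-rel}\\ \hline
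oblivious $\nu$-reliable & $n\cdot\tilde O(\nu^{-1}(\log\log n)^2)$ \cite{BHO2,FL} & $O(n/\nu)$ & Theorem~\ref{thm:lb-obl}\\ \hline
$O(f(k))$-robust & $O(n\log n)$ for $f(k)=k^2$ in $\mathbb R^d$ \cite{BDMS} & $O(n\sum_{k\le n}1/f(k))$ & Theorem~\ref{thm:lb-rob}\\ \hline
\end{tabular}}
\caption{\small Number of edges for stretch $1+\eps$, with $\eps$ and the dimension fixed. Here $\tilde O(x)$ hides factors polylogarithmic in $x$.}
\label{tab}
\end{table}

\paragraph{Massive failures: the line and beyond.}
Bose, Dujmovi\'c, Morin and Smid~\cite{BDMS} proposed to give up a few survivors in exchange for sparsity. They built spanners in $\mathbb R^d$ with $O(n\log n)$ edges in which $k$ failures damage $O(k^2)$ points, for all $k$ at once. They also showed that damage $O(k)$ requires $\Omega(n\log n)$ edges, even on a line.

Buchin, Har-Peled and Ol\'ah~\cite{BHO1} matched this bound on the line and for point sets of polynomial spread, with damage only $(1+\nu)k$. For arbitrary points in $\mathbb R^d$ they needed $O(n\log n(\log\log n)^6)$ edges, and they asked whether $O(n\log n)$ suffice. A bound of $O(n\log^2n\log\log n)$ was found independently in~\cite{BCDM}. There is a similar gap when the failures are oblivious to a randomized construction: $O(n)$ edges suffice on the line, but the bound in $\mathbb R^d$ is larger by a factor of about $(\log\log n)^2$~\cite{BHO2}. Filtser and Le~\cite{FL} extended both results to doubling metrics with the same losses. As far as we know, both gaps have remained open, even in the plane.

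\paragraph{Theoretical model.}
Let $P$ be a metric space with $n\ge2$ points, and let $|pq|$ denote its distances. It has \emph{doubling dimension} at most $d$ if every ball can be covered by $2^d$ balls of half the radius. A subset of $\mathbb R^d$ has doubling dimension $O(d)$. In a graph $G$ on $P$, an edge $pq$ has length $|pq|$, and $d_G$ denotes shortest-path distance.

Fix a stretch $t$. An \emph{attack} is a set $B\subseteq P$. A \emph{damage set} of $B$ is a set $B^+\supseteq B$ such that $d_{G-B}(p,q)\le t|pq|$ for all $p,q\notin B^+$.
\begin{itemize}
\item $G$ is a \emph{$\nu$-reliable} $t$-spanner if every $B$ has a damage set with $|B^+\setminus B|\le\nu|B|$.
\item A random graph $G$ is an \emph{oblivious $\nu$-reliable} $t$-spanner if, for every fixed $B$, a smallest damage set satisfies $\mathbb E\,|B^+\setminus B|\le\nu|B|$.
\item $G$ is an \emph{$f(k)$-robust} $t$-spanner if every $B$ has a damage set with $|B^+|\le f(|B|)$.
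\end{itemize}

\paragraph{Our result.}
We close both gaps in every doubling metric, and we find the optimal trade-off between size and robustness. The bounds are listed in Table~\ref{tab} and proved in Theorem~\ref{thm:main}. Their dependence on $\nu$ is also optimal, and it improves on~\cite{BHO1,BHO2} even for the line. All the surviving paths we construct have $O(\log n)$ edges.

Our construction shares some features with the scheme that Cho, Shin and Oh~\cite{CSO} use to build distance oracles on a given fault-tolerant spanner. They protect only nearby pairs of net points, and they split the scales into a few widely separated classes. A query is routed through a \emph{kernel} having boundedly many vertices per scale around each terminal, along connections that are \emph{safe} from the failures. They bound the number of failures in advance and do not treat reliability.

We also use net pairs and classes of scales, but the scales of our kernels \emph{count points} instead of measuring distance. This lets us charge the damage to an attack of any size. The difficulty is that a path with one vertex per counting scale can make $\log n$ hops of about the same length. We overcome it with a rule for ordering the leaves of a cluster tree: \emph{a left child puts its larger subtree on the left, and a right child puts it on the right}. In this order, the hop lengths are dominated by three nested geometric series, whatever the number of hops (Lemma~\ref{lem:outward}).

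\paragraph{Related work.}
The reduction of reliable spanners to the line through a few orderings is due to~\cite{BHO1}, and it uses the locality-sensitive orderings of Chan, Har-Peled and Jones~\cite{CHJ}. That reduction pays for every hop, and repairing the resulting stretch causes the $\log\log n$ factors. Lemma~\ref{lem:outward} is the new ingredient that removes this payment.

Several of our other tools adapt known ones. Our trees are variants of the covers in~\cite{BFN,FL}, and comparing subtrees by size goes back to~\cite{ST}. Lemma~\ref{lem:shadow} is a form of the shadow bound of~\cite{BHO1}. Section~\ref{sec:rel} follows the local-expander argument for depth-robust graphs~\cite{EGS,ABP}, with added control over the shape of the paths. Section~\ref{sec:obl} uses a random tournament as in~\cite{BHO2}, with other parameters and a sharper analysis. We prove everything we use.

Reliable spanners have also been studied for general metrics~\cite{HMO,FL} and with respect to total weight~\cite{FGN}. For a bounded number of vertex failures, see~\cite{LST} for optimal geometric spanners and~\cite{Long} for recent distance oracles in general graphs.

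\section{Preliminaries}
Throughout, $\eps,\nu\in(0,1/2]$ and $d\ge1$ is an integer. We write $[n]=\{1,\dots,n\}$. Intervals of positions consist of integers, so $[p,p+L)$ has $L$ elements. Given an attack $B$, a point outside $B$ is \emph{alive}.

\begin{definition}
A strictly monotone sequence $y_0,y_1,\dots$ of integers is \emph{spreading} if $|y_{i+1}-y_0|\ge2|y_i-y_0|$ for all $i$. A sequence $x_0<\dots<x_m$ is a \emph{kernel path} if, for some $a<m$, both $x_0,\dots,x_a$ and $x_m,x_{m-1},\dots,x_{a+1}$ are spreading. We call $x_ax_{a+1}$ its \emph{middle edge}.
\end{definition}

A single edge is a kernel path, and a kernel path in $[n]$ has at most $2\log_2n+3$ edges. For a graph $H$ on $[n]$ and $B\subseteq[n]$, a \emph{kernel damage set} is a set $B^+\supseteq B$ such that any two points outside $B^+$ are joined by a kernel path in $H-B$.

\subsection{Generalization Lemma}
The next lemma allows us to work on the line, provided that we only use kernel paths. We prove it in Section~\ref{sec:gen}.

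\begin{lemma}\label{lem:gen}
Let $P$ have doubling dimension at most $d$. There are $N=(d/\eps)^{O(d)}$ bijections $\sigma_1,\dots,\sigma_N\colon[n]\to P$ with the following property. For any distinct $p,q\in P$, some $\sigma_i$ maps every kernel path between $\sigma_i^{-1}(p)$ and $\sigma_i^{-1}(q)$ to a path of length at most $(1+\eps)|pq|$.
\end{lemma}

\subsection{Utilized tools}
\paragraph{Nets.}
An \emph{$r$-net} of $P$ is a maximal subset with pairwise distances greater than $r$. Every point of $P$ is within distance $r$ of it. A ball of radius $R\ge r$ can be covered by $(4R/r)^d$ balls of radius at most $r/2$, and so it contains at most $(4R/r)^d$ points of an $r$-net. We call this the \emph{packing bound}.

\paragraph{Density of failures.}
Let $B\subseteq[n]$. For an alive point $p$, let $\rho^+(p)$ be the largest fraction of failed points in an interval $[p,q]\subseteq[n]$. Define $\rho^-(p)$ in the same way with intervals $[q,p]$.

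\begin{observation}\label{obs:cover}
Suppose that each point of a finite set $S$ is the left end of a given interval. Then some pairwise disjoint intervals among these cover $S$. The same holds for right ends.
\end{observation}
\begin{proof}
Repeatedly take the interval of the leftmost uncovered point of $S$.
\end{proof}

\begin{lemma}\label{lem:shadow}
For $0<\tau<1$, at most $\frac{1-\tau}{\tau}|B|$ alive points have $\rho^+(p)>\tau$. Moreover, $\sum_{p\notin B}\rho^+(p)^k\le|B|/(k-1)$ for every $k\ge2$. The same holds for $\rho^-$.
\end{lemma}
\begin{proof}
By Observation~\ref{obs:cover}, these points are covered by disjoint intervals whose failed fraction exceeds $\tau$. Each such interval has at most $(1-\tau)/\tau$ alive points per failed point. This gives the first claim. Consequently,
\[
\sum_{p\notin B}\rho^+(p)^k=\int_0^1k\tau^{k-1}\,\bigl|\{p\notin B:\rho^+(p)>\tau\}\bigr|\,d\tau
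\le|B|\int_0^1k\tau^{k-2}(1-\tau)\,d\tau=\frac{|B|}{k-1}.\qedhere
\]
\end{proof}

\paragraph{Local expanders.}
We need sparse graphs in which large nearby sets are always adjacent.

\begin{lemma}\label{lem:exp}
For positive integers $n,L$ and $0<\beta\le1/2$, there is a graph $J(n,L,\beta)$ on $[n]$ of maximum degree $O(\beta^{-1}\log\beta^{-1})$ with the following property. Any two disjoint sets of size at least $\beta L$ that lie in a common interval of $L$ integers are joined by an edge.
\end{lemma}
\begin{proof}
Let $h=\lceil\beta L\rceil$. We first build a gadget on $2L$ vertices in which any two disjoint $h$-sets are adjacent. If $\beta L\le1$, we take the complete graph. Otherwise, let $\Lambda=\ln(2e/\beta)$, draw $\lceil8\Lambda/\beta\rceil$ independent random permutations, and join each vertex to its images.

For fixed disjoint $h$-sets $X$ and $Y$, one permutation maps no point of $X$ into $Y$ with probability at most $(1-\frac h{2L})^h\le e^{-\beta h/2}$. So $X$ and $Y$ are nonadjacent with probability at most $e^{-4\Lambda h}$. There are at most $(2eL/h)^{2h}\le e^{2\Lambda h}$ such pairs. Hence the gadget fails with probability at most $e^{-2\Lambda h}\le e^{-4\beta L}<1$.

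Place a copy of the gadget on $(aL,(a+2)L]$ for each integer $a\ge0$, and delete the vertices above $n$. A subset of $[n]$ lying in an interval of $L$ integers is contained in one copy, and each vertex is in at most two copies.
\end{proof}

\section{Reliable Spanners on the Line}\label{sec:rel}
\subsection{Construction}
Let $\alpha=\nu/4$ and $\beta=\alpha/6$. The graph $H$ is the union of $J(n,L,\beta)$ over all powers of two $L\le2n$. Given an attack $B$, an alive point $p$ is \emph{safe} if $\rho^+(p)$ and $\rho^-(p)$ are at most $1-\alpha$. By Lemma~\ref{lem:shadow}, at most $\frac{2\alpha}{1-\alpha}|B|\le\nu|B|$ alive points are not safe.

\subsection{Correctness}
For a safe point $p$, let $R(p)$ be the set of points that can be reached from $p$ by an increasing spreading path in $H-B$. It contains $p$.

\begin{lemma}\label{lem:reach}
Let $p$ be safe, and let $L$ be a power of two with $[p,p+L)\subseteq[n]$. Then at most $2\beta L$ alive points of $[p,p+L)$ lie outside $R(p)$. In particular, $|R(p)\cap[p,p+L)|\ge4\beta L$.
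\end{lemma}
\begin{proof}
The second claim follows from the first, since the interval has at least $\alpha L=6\beta L$ alive points. We use induction on $L$, the case $L=1$ being trivial.

Let $X=\{p\}$ if $L=2$, and let $X=R(p)\cap[p,p+L/4)$ if $L\ge4$. In both cases $|X|\ge\beta L$. Let $Y$ be the set of alive points of $[p+L/2,p+L)$ outside $R(p)$. Any $x\in X$ and $y\in Y$ satisfy $y-p\ge2(x-p)$, so an edge $xy$ would put $y$ in $R(p)$. Thus $X$ and $Y$ are nonadjacent, and Lemma~\ref{lem:exp} gives $|Y|<\beta L$. By induction, the first half of the interval contributes at most $\beta L$ further points.
\end{proof}

\begin{theorem}\label{thm:line-rel}
There is a graph on $[n]$ of maximum degree $O(\nu^{-1}\log\nu^{-1}\cdot\log n)$ in which every attack $B$ has a kernel damage set with $|B^+\setminus B|\le\nu|B|$.
\end{theorem}
\begin{proof}
It remains to join two safe points $p<q$. Choose a power of two $L$ with $2L\le q-p+1<4L$. By Lemma~\ref{lem:reach}, spreading paths from $p$ reach at least $4\beta L$ points of $[p,p+L)$. By symmetry, spreading paths from $q$ reach at least $4\beta L$ points of $(q-L,q]$. An edge of $J(n,4L,\beta)$ joins these two sets, and it is the middle edge of a kernel path in $H-B$.
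\end{proof}

\section{Oblivious Reliable Spanners on the Line}\label{sec:obl}
\subsection{Construction}
Let $K=\lceil\log_4n\rceil$. For $0\le i\le K$, split $[4^K]$ into intervals of length $4^i$, called \emph{$i$-blocks}. The \emph{leader} of a $0$-block is its only element. For $i\ge1$, each $i$-block independently picks its leader uniformly from the leaders of its four $(i-1)$-blocks. Thus, for a fixed $i$, the leaders of the $i$-blocks are independent and uniform in their blocks. Let $\lev(x)$ be the largest $i$ such that $x$ leads an $i$-block.

Let $M=\lceil2e/\nu\rceil+1$ and $L_i=8^iM$. Two points $x,y\in[n]$ are adjacent in $H$ if
\[
|x-y|\le64L_i,\qquad\text{where } i=\min\{\lev(x),\lev(y)\}.
\]
There are at most $4n/4^i$ leaders of $i$-blocks, and each has at most $64L_i/4^i=64\cdot2^iM$ such leaders within distance $64L_i$ on its right. Summing over $i$, we see that $H$ always has at most $512Mn$ edges.

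\subsection{Correctness}
Fix an attack $B$. In this section, an alive point $p$ is \emph{safe} if, for every $i\ge0$, each of the intervals $[p,p+L_i)$ and $(p-L_i,p]$ that is contained in $[n]$ has an alive point of level at least $i$.

\begin{lemma}\label{lem:obl-path}
Any two safe points $p<q$ are joined by a kernel path in $H-B$.
\end{lemma}
\begin{proof}
For $y\ge p$, let $i(y)$ be the least $i\ge0$ with $y-p<L_i$. Call $y$ a \emph{relay} if it is alive and $\lev(y)\ge i(y)$. We show by induction on $y$ that each relay is reached from $p$ by a spreading path in $H-B$.

If $i(y)\le2$, then $y=p$ or $py$ is an edge. Otherwise, let $i=i(y)$, so that $L_{i-1}\le y-p<L_i$. Since $p$ is safe, $[p,p+L_{i-2})$ contains an alive point $x$ of level at least $i-2$. This point is a relay, and $y-p\ge2(x-p)$. Also, $xy$ is an edge because $y-x<L_i=64L_{i-2}$. So the path to $x$ extends to $y$.

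If $q-p+1<2L_0$, then $pq$ is an edge. Otherwise, choose $i$ with $2L_i\le q-p+1<16L_i$, and take alive points $x\in[p,p+L_i)$ and $y\in(q-L_i,q]$ of level at least $i$. They are adjacent. There is a spreading path from $p$ to the relay $x$ and, by symmetry, one from $q$ to $y$.
\end{proof}

\begin{lemma}\label{lem:obl-loss}
The expected number of alive points that are not safe is at most $\nu|B|$.
\end{lemma}
\begin{proof}
Let $p$ be alive. The condition for $i=0$ is met by $p$ itself. Let $i\ge1$ with $[p,p+L_i)\subseteq[n]$, and put $k=2^iM-1$. The interval has length $(k+1)4^i$, so it contains $k$ complete $i$-blocks. Their failed fractions sum to at most $(k+1)\rho^+(p)$. By independence and the AM--GM inequality, all $k$ leaders fail with probability at most
\[
\Bigl(\frac{k+1}{k}\,\rho^+(p)\Bigr)^k\le e\,\rho^+(p)^k .
\]
We sum over $p$ using Lemma~\ref{lem:shadow}, and then over $i$ and the two directions. The result is at most
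\[
2e|B|\sum_{i\ge1}\frac1{2^iM-2}\le\frac{2e|B|}{M-1}\le\nu|B|.\qedhere
\]
\end{proof}

Lemmas~\ref{lem:obl-path} and~\ref{lem:obl-loss} give the following theorem.

\begin{theorem}\label{thm:line-obl}
There is a random graph on $[n]$, always with $O(n/\nu)$ edges, in which every fixed attack $B$ has a kernel damage set with $\mathbb E\,|B^+\setminus B|\le\nu|B|$.
\end{theorem}

\section{Robust Spanners on the Line}\label{sec:rob}
We call $f$ \emph{admissible} if $f(0)=0$, $f(1)=1$, the ratio $f(k)/k$ is nondecreasing, and $f(2k)\le cf(k)$ for some constant $c$. Such a function satisfies $f(a)+f(b)\le f(a+b)$. Hidden constants may depend on $c$. We write
\[
S_f(n)=\sum_{k=1}^n\frac1{f(k)} .
\]

\subsection{Construction}
For a power of four $L$, let $g(L)$ be the largest power of two $g$ with $f(g)\le L$. Then $g(L)\le L<f(2g(L))$. Since $f(8g(L))\ge4f(2g(L))>4L$, we also have $g(L)\le g(4L)\le4g(L)$.

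The \emph{$L$-landmarks} are the multiples of $L/g(L)$ in $[n]$. An interval of length $L$ in $[n]$ contains exactly $g(L)$ of them, and every $4L$-landmark is an $L$-landmark. For each power of four $L\le n$, we place the graph $J(\cdot,16g(L),1/64)$ on the $L$-landmarks in their natural order. The union $H$ of these graphs has the following property.
\begin{itemize}
\item[$(*)$] Any two disjoint sets of at least $g(L)/4$ $L$-landmarks each, lying in a common interval of $16L$ integers, are adjacent.
\end{itemize}
The graph $H$ has $O(n\sum_Lg(L)/L)$ edges. The terms with $g(L)=g$ have $L\ge f(g)$, so they sum to $O(g/f(g))=O(\sum_{g/2<k\le g}1/f(k))$. Hence $H$ has $O(nS_f(n))$ edges.

\subsection{Correctness}
\begin{theorem}\label{thm:line-rob}
For admissible $f$, there is a graph on $[n]$ with $O(nS_f(n))$ edges in which every attack $B$ has a kernel damage set of size $O(f(|B|))$.
\end{theorem}
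\begin{proof}
Here we call $p$ \emph{safe} if, for every power of four $L$, each of $[p,p+2L)$ and $(p-2L,p]$ contains fewer than $g(L)/4$ failed points. Taking $L=1$ shows that $p$ and the positions next to it are alive.

A violating interval with $k$ failed points has length $2L<2f(2g(L))\le2f(8k)\le2c^3f(k)$. By Observation~\ref{obs:cover} and the superadditivity of $f$, at most $4c^3f(|B|)$ points are not safe.

Let $p$ be safe and $[p,p+2L)\subseteq[n]$. We claim that spreading paths from $p$ in $H-B$ reach a set $X_L$ of at least $g(L)/2$ $L$-landmarks in $[p+L,p+2L)$. For $L=1$, property $(*)$ gives the edge from $p$ to $p+1$. For the step from $L$ to $4L$, consider the $g(4L)$ many $4L$-landmarks in $[p+4L,p+8L)$. By $(*)$, fewer than $g(L)/4\le g(4L)/4$ of them have no neighbor in $X_L$. Fewer than $g(4L)/4$ of them have failed. Each remaining one extends a spreading path ending in $X_L$, which proves the claim.

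Now let $p<q$ be safe. If $q-p+1<4$, they are adjacent by $(*)$. Otherwise, choose a power of four $L$ with $4L\le q-p+1<16L$. Then $(*)$ gives a middle edge between $X_L$ and the corresponding set for $q$ in $(q-2L,q-L]$.
\end{proof}

\paragraph{Remark.}
The size is linear whenever $\sum_k1/f(k)$ converges. As we recall it, \cite{BDMS} also states superlinear lower bounds for some such functions, including polynomials. Theorem~\ref{thm:line-rob} rules out bounds of that kind, while their bound for $f(k)=O(k)$ is unaffected.

Here is an independent check that linear size is possible. Start with the path on $[n]$. For each power of two $k$, form a group of $k+1$ consecutive points at each multiple of $2k^3$, and join consecutive groups completely. This adds $O(n/k)$ edges, so there are $O(n)$ in total. If $|B|\le k$, every group has a survivor. Hence any two points farther than $4k^3$ from $B$ are joined by a monotone path, and the graph is an $O(k^4)$-robust $1$-spanner.

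\section{Proof of the Generalization Lemma}\label{sec:gen}
We first build a few cluster trees from pairs of net points, and then order their leaves.

\subsection{Net-Pair Trees}
A \emph{$\kappa$-tree} is a rooted tree with leaf set $P$ in which every internal node has two children, together with labels $\lambda(z)\ge0$ such that
\begin{itemize}
\item[(T1)] the leaves below $z$ form a set of diameter at most $\lambda(z)$, and
\item[(T2)] along any downward path starting at $z$, the labels are nonincreasing and sum to at most $\kappa\lambda(z)$.
\end{itemize}

\begin{lemma}\label{lem:trees}
For every integer $b\ge3$, there are $2^{O(db)}$ $\kappa$-trees, where $\kappa=2d(b+9)$, with the following property. For any distinct $p,q\in P$, there is a tree in which both children of the lowest common ancestor of $p$ and $q$ have label at most $2^{2-b}|pq|$.
\end{lemma}
\begin{proof}
Let $w=b+5$, and scale $P$ so that its smallest distance is $2^w$. For each integer $j$, fix a $2^j$-net $\Net_j$. A \emph{$j$-pair} is a pair $\{x,y\}\subseteq\Net_j$ with $2^{j+b-1}\le|xy|\le2^{j+b+2}$. Two $j$-pairs \emph{conflict} if an endpoint of one is within distance $3\cdot2^j$ of an endpoint of the other. By the packing bound, each $j$-pair conflicts with $2^{O(db)}$ others. We color the $j$-pairs greedily so that conflicting pairs get different colors, using one palette of $2^{O(db)}$ colors for all $j$.

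\emph{Construction.} We build a tree for each color and each residue $r\in\{0,\dots,w-1\}$. We start with singleton clusters of label $0$. To \emph{merge} several clusters with label $\lambda$ means to join their roots by a binary tree of minimum height whose new nodes have label $\lambda$. Merging a single cluster changes nothing.

We run rounds $j=r,r+w,r+2w,\dots$ until one cluster remains. The invariant is that, at the start of round $j$, the clusters have distinct \emph{centers} in $\Net_{j-2}$, and each cluster lies within distance $2^{j-1}$ of its center. Thus each cluster has diameter at most $2^j$. The invariant holds at first because $\Net_{r-2}=P$. Round $j$ has three steps.
\begin{enumerate}
\item For each endpoint $x$ of a $j$-pair of the chosen color, merge all clusters having a point within distance $2^j$ of $x$, with label $2^{j+2}$. Call the result $A_x$.
\item For each $j$-pair $\{x,y\}$ of the chosen color, merge $A_x$ and $A_y$ with label $2^{j+b+3}$.
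\item Assign each current cluster to a point of $\Net_{j+w-2}$ within distance $2^{j+w-2}$ of one of its points. Merge the clusters assigned to the same net point, with label $2^{j+w}$, and make that point their center.
\end{enumerate}
The endpoints used in Step~1 are more than $3\cdot2^j$ apart, so no cluster is claimed twice. The set $A_x$ lies within distance $2^{j+1}$ of $x$. Hence, after Step~2, every cluster has diameter at most $2^{j+b+2}+2^{j+2}\le2^{j+b+3}=2^{j+w-2}$. After Step~3, every cluster lies within distance $2^{j+w-1}$ of its center. This proves the invariant and (T1).

\emph{Labels.} Consider a cluster at the end of round $j$. The clusters from the start of the round that it contains have distinct centers in $\Net_{j-2}$, all within distance $2^{j+w}$ of its center. By the packing bound, there are at most $2^{d(w+4)}$ of them. So every merge has height at most $d(w+4)$. Successive steps use strictly increasing powers of two as labels. Thus a downward path has at most $d(w+4)$ nodes of each positive label, which gives (T2) with $\kappa=2d(w+4)$.

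\emph{Pairs.} Given $p\ne q$, choose $j$ with $2^{j+b}\le|pq|<2^{j+b+1}$. By our scaling, $j\ge0$. Choose $x,y\in\Net_j$ within distance $2^j$ of $p$ and $q$, respectively. Then $\{x,y\}$ is a $j$-pair. Consider the tree of its color and of residue $j\bmod w$. Before round $j$, all clusters have diameter at most $2^j<|pq|$, so this round is executed. In it, $p\in A_x$ and $q\in A_y$, and these two clusters become siblings. Their labels are at most $2^{j+2}\le2^{2-b}|pq|$.
\end{proof}

\subsection{The Outward Order}
We order the children in a $\kappa$-tree from the top down. The children of the root are ordered arbitrarily. If an internal node is a left child, we put its child with more leaves on the left. If it is a right child, we put its child with more leaves on the right. Ties are broken arbitrarily. Numbering the leaves $1,\dots,n$ from left to right gives the \emph{outward order}.

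Fix a spreading sequence $y_0,y_1,\dots$ in this order. A node is \emph{charged} if it is the lowest common ancestor of two consecutive terms. Since the sequence is monotone and the tree is binary, a node is charged by at most one consecutive pair. Let $\cost(z)$ be the sum of the labels of the charged nodes in the subtree of $z$.

\begin{lemma}\label{lem:outward}
Every node $z$ satisfies $\cost(z)\le3\kappa^3\lambda(z)$.
\end{lemma}
\begin{proof}
The ordering rule is invariant under reflection, so we may assume that the sequence is increasing. Call a node \emph{late} if all its leaves are greater than $y_0$. A node whose leaves are all smaller than $y_0$ has cost $0$. We treat the other nodes in three cases.

\emph{Case 1: $z$ is late and is a left child.} Follow left children from $z$ down to a leaf. Let $z'$ be an internal node of this path, and let its right child have the leaves $y_0+a+1,\dots,y_0+a+s$. Since $z'$ is a left child, its own left child has at least $s$ leaves. These are all greater than $y_0$, and so $a\ge s$. Hence any two leaves $y<y'$ of the right child satisfy
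\[
y'-y_0\le2a<2(y-y_0).
\]
Therefore the subtree of the right child contains at most one term of the sequence, and so it has no charged node. All charged nodes in the subtree of $z$ thus lie on the path, and (T2) gives $\cost(z)\le\kappa\lambda(z)$.

\emph{Case 2: $z$ is late.} Follow right children from $z$ down to a leaf. Case~1 applies to the left child of each internal node $z'$ of this path. So $z'$ and its left subtree together contribute at most $(1+\kappa)\lambda(z')$. By (T2), $\cost(z)\le\kappa(1+\kappa)\lambda(z)$.

\emph{Case 3: $y_0$ is a leaf of the subtree of $z$.} Follow the path from $z$ to $y_0$. A subtree hanging off this path on the left has cost $0$, and one hanging off on the right is late. By Case~2 and (T2),
\[
\cost(z)\le\kappa\bigl(1+\kappa(1+\kappa)\bigr)\lambda(z)\le3\kappa^3\lambda(z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gen}]
Choose $b=O(\log(d/\eps))$ with $b\ge3$ and $64\kappa^32^{-b}\le\eps$, where $\kappa=2d(b+9)$. We take the outward orders of the $2^{O(db)}=(d/\eps)^{O(d)}$ trees of Lemma~\ref{lem:trees}.

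Given $p\ne q$, consider the tree that the lemma provides for them. Let $u$ and $v$ be the children of their lowest common ancestor, and let $\mu=\lambda(u)+\lambda(v)\le2^{3-b}|pq|$. A kernel path between $p$ and $q$ is monotone. So it visits only leaves of $u$ and $v$, and exactly one of its edges passes from one of these subtrees to the other. By (T1), this edge has length at most $|pq|+\mu$.

If the middle edge is a different edge, its length is at most $\mu$. Each remaining edge belongs to one of the two spreading sequences, and its length is at most the label of the node it charges. That node is in the subtree of $u$ or $v$. By Lemma~\ref{lem:outward}, each sequence contributes at most $3\kappa^3\mu$. The total length is at most
\[
|pq|+(2+6\kappa^3)\mu\le(1+64\kappa^32^{-b})|pq|\le(1+\eps)|pq|.\qedhere
\]
\end{proof}

\subsection{Spanners in Doubling Metrics}
\begin{theorem}\label{thm:main}
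Let $P$ be an $n$-point metric of doubling dimension at most $d$, and let $\eps,\nu\in(0,1/2]$. For some $C=(d/\eps)^{O(d)}$, the set $P$ has
\begin{enumerate}
\item[(i)] a $\nu$-reliable $(1+\eps)$-spanner of maximum degree $O(C\nu^{-1}\log\nu^{-1}\cdot\log n)$,
\item[(ii)] an oblivious $\nu$-reliable $(1+\eps)$-spanner that always has $O(Cn/\nu)$ edges, and
\item[(iii)] an $O(Cf(k))$-robust $(1+\eps)$-spanner with $O(CnS_f(n))$ edges, for every admissible $f$.
\end{enumerate}
In all three cases, the stretch is attained by paths with $O(\log n)$ edges.
\end{theorem}
\begin{proof}
Take $\sigma_1,\dots,\sigma_N$ from Lemma~\ref{lem:gen}. For (i) and (ii), let $H$ be the graph of Theorem~\ref{thm:line-rel} and of Theorem~\ref{thm:line-obl}, respectively, with parameter $\nu/N$. For (iii), let $H$ be the graph of Theorem~\ref{thm:line-rob}. The graph $G=\bigcup_i\sigma_i(H)$ satisfies the stated degree or size bound with $C=N^3$.

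Given $B\subseteq P$, let $D_i$ be the kernel damage set of $\sigma_i^{-1}(B)$ in $H$, and put $B^+=\bigcup_i\sigma_i(D_i)$. Summing over $i$ gives the required bound on $|B^+\setminus B|$, on its expectation, or on $|B^+|$. Two points outside $B^+$ are joined by a kernel path avoiding $B$ in each of the $N$ orders. By Lemma~\ref{lem:gen}, one of these paths has stretch at most $1+\eps$.
\end{proof}

For fixed $\eps$ and $d$, the constructions take time polynomial in the input size and $1/\nu$. In (i) and (iii), randomness is used only for the gadgets of Lemma~\ref{lem:exp}. One gadget for each power of two suffices, so they are all correct with probability at least $1-\sum_{i\ge0}e^{-4\cdot2^i}>0.9$. In that event, the spanner withstands all attacks simultaneously.

\section{Matching Lower Bounds}
In this section the stretch $t\ge1$ is a fixed integer, and hidden constants may depend on it. The set $[n]$ carries the usual metric of the line. The first bound sharpens the $\Omega(n\log n)$ bound of~\cite{BDMS}. Its counting step is the standard one for dispersers~\cite{RT}.

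\begin{theorem}\label{thm:lb-rel}
Let $c=4t+3$, $\nu\le(4c)^{-2}$ and $n\ge\nu^{-4}$. Every $\nu$-reliable $t$-spanner of $[n]$ has $\Omega(\nu^{-1}\log\nu^{-1}\cdot n\log n)$ edges.
\end{theorem}
\begin{proof}
Let $L$ be a power of three with $\nu^{-2}\le L\le n/c$. There are $\Omega(\log n)$ such values, since $\nu^{-2}\le n^{1/2}$ and $4c\le n^{1/8}$. Split an interval $I\subseteq[n]$ of length $cL$ into five consecutive parts of lengths $2tL,L,L,L,2tL$. Let $U$ and $W$ be the second and fourth parts. Put $h=\lfloor\nu cL\rfloor+1$, so that $h\le2\nu cL\le L/4$.

We claim that any $h$-sets $X\subseteq U$ and $Y\subseteq W$ are adjacent. If not, consider the attack $B=I\setminus(X\cup Y)$. Since $\nu|B|<h$, some $x\in X$ and $y\in Y$ lie outside its damage set. Any path between them that avoids $B$ leaves $I$. So it is longer than $4tL>t|x-y|$, a contradiction.

Let $DL$ be the number of edges between $U$ and $W$, and suppose first that $D\le L/8$. At least $L/2$ points of $W$ have at most $2D$ neighbors in $U$. Such a point has no neighbor in a random $h$-subset of $U$ with probability at least $(1-2h/L)^{2D}\ge e^{-8hD/L}$. By the claim, $(L/2)e^{-8hD/L}<h$. As $L/(2h)\ge1/(4c\nu)\ge\nu^{-1/2}$, we obtain
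\[
D\ge\frac{\ln\nu^{-1}}{32c\nu}.
\]
This also holds if $D>L/8$, because $L\ge\nu^{-2}$.

Taking $\lfloor n/(cL)\rfloor$ disjoint intervals $I$, we find $\Omega(n\nu^{-1}\log\nu^{-1})$ edges of length strictly between $L$ and $3L$. Different values of $L$ give disjoint sets of edges.
\end{proof}

\begin{theorem}\label{thm:lb-obl}
For $1/n\le\nu\le1/4$, every oblivious $\nu$-reliable $t$-spanner of any $n$-point metric has $\Omega(n/\nu)$ edges in expectation.
\end{theorem}
\begin{proof}
Let $m$ be the expected number of edges of the spanner $G$. Choose a uniformly random set $A$ of $\lceil4\nu n\rceil\le5\nu n$ points, independently of $G$, and attack its complement. The set $A\setminus B^+$ lies in one component of $G[A]$, so its size is at most $1+|E(G[A])|$. Taking expectations gives $4\nu n-\nu n\le1+25\nu^2m$. Thus $m\ge2n/(25\nu)$.
\end{proof}

\begin{theorem}\label{thm:lb-rob}
Let $f$ be admissible, and let $C\ge1$ be a constant. For large $n$, every $Cf(k)$-robust $t$-spanner of $[n]$ has $\Omega(nS_f(n))$ edges.
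\end{theorem}
\begin{proof}
As in~\cite{BDMS}, we attack the edges that pass over a point. An edge $ab$ \emph{crosses} the integer $x$ if $a\le x<b$. Fix $x$ with $n/3\le x\le2n/3$, and sort the edges crossing it by length. Let $k^*$ be the largest $k$ with $Cf(k)+1\le n/3$.

Let $1\le k\le k^*$ and $h=\lfloor Cf(k)\rfloor+1$. Attack one endpoint of each of the first $k-1$ crossing edges, or of all of them if there are fewer. The damage set has fewer than $h$ points, so it misses some $p\in(x-h,x]$ and some $q\in(x,x+h]$. The surviving path between them contains a crossing edge of length at most $2th$. Hence the $k$-th crossing edge exists and has length at most $4tCf(k)$.

An edge of length $\ell$ crosses exactly $\ell$ integers. Therefore the number of edges is
\[
\sum_x\ \sum_{ab\text{ crosses }x}\frac1{b-a}\ \ge\ \Bigl\lfloor\frac n3\Bigr\rfloor\sum_{k\le k^*}\frac1{4tCf(k)} .
\]
Finally, $\sum_{k\le k^*}1/f(k)\ge1$, while each term of $S_f(n)$ with $k>k^*$ is $O(1/n)$. So $\sum_{k\le k^*}1/f(k)=\Omega(S_f(n))$.
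\end{proof}

\section{Conclusion}
We showed that, for fixed stretch $1+\eps$ and fixed doubling dimension, surviving massive failures costs only a constant factor more than it does on a line. Reliability takes $\Theta(\nu^{-1}\log\nu^{-1}\cdot n\log n)$ edges against arbitrary attacks, and $\Theta(n/\nu)$ edges against oblivious ones. For admissible $f$, linear-size $O(f(k))$-robust spanners exist for all point sets exactly when $\sum_k1/f(k)$ converges.

We did not optimize the factor $(d/\eps)^{O(d)}$. When $d$ is not constant, it is larger than the factor $\eps^{-O(d)}$ of~\cite{FL}, and the right dependence on $\eps$ and $d$ remains open. Our paths avoid $B$ but may pass through $B^+\setminus B$. It would be interesting to know whether the same sizes suffice when they must avoid all of $B^+$.

\end{document}
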